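\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Hyp}{\mathcal H_+}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Multi-component $P(\Phi)_2$ measures and hypoelliptic polynomials}
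\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine which polynomials $P$ in several variables define a $P(\Phi)_2$ measure on the torus. The measure is normalizable if and only if $P(x)+\frac12|x|^2$ is non-constant, bounded below, and hypoelliptic in the sense of H\"ormander. We obtain a similar characterization in the presence of a Wick-ordered $L^2$-cutoff. For rougher Gaussian fields in the Wick renormalizable regime, we find the exact threshold for normalizability without cutoff, and we show that a phase transition in the coupling constant takes place at this threshold. This settles the normalizability problem studied by Nagoji (2023).
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study the stability problem for Euclidean field theories with several scalar fields. Given a real polynomial $P$ on $\R^n$, we ask when
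\begin{equation}\label{gibbs}
d\rho(u)=\Z^{-1}\exp\Big(-\int_{\T^2}:\!P(u(z))\!:dz\Big)\,d\mu(u)
\end{equation}
defines a probability measure. Here $\mu$ is the law of $n$ independent massive Gaussian free fields, and the colons denote Wick ordering.

For $n=1$, the construction goes back to Nelson \cite{Nel} and Glimm \cite{Gli}; see also \cite{Sim}. If $\deg P\ge3$, the measure exists exactly when $P$ is bounded below. The reason is that Wick ordering adds only terms of lower degree, which the leading term dominates. The same argument applies for $n\ge2$ when the leading homogeneous part of $P$ is positive away from the origin. This includes the radial interactions considered, for instance, in the recent work \cite{NYZ}. If the leading part vanishes in some directions, however, the counterterms may dominate there. For example, $P=x_1^2x_2^2$ is non-negative and yet has $\Z=\infty$.

The problem for general $P$ was taken up by Nagoji \cite{Nag}, who used the variational method of Barashkov and Gubinelli \cite{BG}. He proved normalizability under the following condition: for some $q>1$ and $\theta<\frac12$, every proper divisor $x^\beta$ of a monomial of $P$ satisfies
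\begin{equation}\label{nagoji}
|x^\beta|^q\les P(x)+\theta|x|^2+C .
\end{equation}
He also gave criteria for non-normalizability along monomial curves, treated the example above, and obtained analogous results for fractional covariances. These conditions depend on the choice of coordinates on $\R^n$, and the gap between them was left open in \cite[Remark 1.9]{Nag}. To our knowledge, they are the best general results available.

An unstable interaction can sometimes be stabilized by a cutoff on the mass, following Lebowitz, Rose, and Speer \cite{LRS}. For one field in two dimensions, a Wick-ordered $L^2$-cutoff stabilizes the cubic interaction, while Brydges and Slade \cite{BS} showed that it does not stabilize the focusing quartic one. See \cite{OST} for both statements for log-correlated fields in any dimension. For several fields, the criteria of \cite{Nag} again leave a gap \cite[Remark 1.13]{Nag}.

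We give necessary and sufficient conditions for both problems. They are expressed through a class of polynomials from the regularity theory of linear partial differential equations.

\subsection{Hypoelliptic polynomials}

\begin{definition}\label{DEF:hyp}
We denote by $\Hyp$ the set of real polynomials $U$ on $\R^n$ such that, as $|x|\to\infty$,
\[
U(x)\to+\infty\qquad\text{and}\qquad \frac{\partial^\ga U(x)}{U(x)}\to0\quad\text{for every }\ga\ne0 .
\]
The \emph{index} $\ka_U$ of $U\in\Hyp$ is the smallest $\ka>0$ such that
\begin{equation}\label{index}
|\partial^\ga U(x)|\les(1+|U(x)|)^{1-|\ga|/\ka}\qquad\text{for all $x$ and }\ga .
\end{equation}
\end{definition}

By H\"ormander's theorem \cite[Section 11.1]{Hor}, $U\in\Hyp$ exactly when $U$ is non-constant and bounded below, and the operator $U(-i\nabla)$ is hypoelliptic. The index exists, is rational, and satisfies $\ka_U\ge\deg U$; see Lemma \ref{LEM:index}. If the leading part of $U$ is positive definite, then $\ka_U=\deg U$. In general the index can be much larger than the degree.

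\begin{example}\label{EX}
Let $U=(x_2-x_1^2)^8+x_1^{10}$, which has degree $16$. With $y=x_2-x_1^2$, we have $|y^ix_1^j|\le U^{i/8+j/10}$. Each differentiation in $x_1$ or $x_2$ lowers the weight $i/8+j/10$ by at least $1/40$. On the parabola $y=0$, we have $\partial_1^8U\sim x_1^8=U^{1-8/40}$ as $|x|\to\infty$. Hence $U\in\Hyp$ and $\ka_U=40$. The polynomial $P=U-\frac12|x|^2$ does not satisfy \eqref{nagoji}, as one sees by taking $x^\beta=x_1^{15}$ on the parabola.
\end{example}

\subsection{Measure construction and main results}

Let $d\ge1$, $L\ge1$, and $\T=(\R/L\mathbb Z)^d$. We write $z$ for points of $\T$, $\xi\in\frac{2\pi}L\mathbb Z^d$ for frequencies, and $x\in\R^n$ for values of the field. Let $\mu$ be the law of $n$ independent real centered Gaussian fields on $\T$ with covariance $(1-\Delta)^{-\al}$. We fix an integer $m\ge2$ with $\deg P\le m$, and we assume throughout that
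\begin{equation}\label{regime}
s:=\frac d2-\al\quad\text{satisfies}\quad 0\le s<\frac d{2m}.
\end{equation}
This is the Wick renormalizable regime of \cite{Nag}. The field is log-correlated when $s=0$, and \eqref{gibbs} is the case $d=2$, $s=0$.

For $N\in\mathbb N$, let $u_N$ be the projection of $u$ onto the frequencies $|\xi|_\infty\le N$. Each component of $u_N(z)$ has variance
\[
c_N=L^{-d}\sum_{|\xi|_\infty\le N}\jb{\xi}^{-2\al},
\]
which grows like $\log N$ if $s=0$ and like $N^{2s}$ if $s>0$. For a polynomial $Q$ on $\R^n$ and $c\in\R$, we write
\[
Q_c=e^{-\frac c2\Delta_x}Q
\]
for its Wick ordering with variance $c$. We then set
\[
V_N(u)=\int_\T P_{c_N}(u_N)\,dz,\qquad \M_N(u)=\int_\T\big(|u_N|^2-nc_N\big)\,dz .
\]
Both sequences are martingales bounded in $L^2(\mu)$; see Subsection \ref{SUB:wick}. We denote their limits by $V$ and $\M$, and put
\[
\Z_N=\int e^{-V_N}d\mu,\qquad \Z=\int e^{-V}d\mu .
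\]
Jensen's inequality and Fatou's lemma give
\begin{equation}\label{ZN}
\Z_N\le\Z\qquad\text{and}\qquad\lim_{N\to\infty}\Z_N=\Z\in(0,\infty].
\end{equation}
Our criteria concern the total potential, which includes the mass term of $\mu$:
\[
U(x)=P(x)+\tfrac12|x|^2 .
\]

\begin{theorem}\label{THM:1}
Let $s=0$, and let $P$ be any real polynomial on $\R^n$.
\begin{itemize}
\item[(i)] \textup{(normalizability)} If $U\in\Hyp$, then $\log\Z\le CL^d$ for all $L\ge1$, with $C$ independent of $L$. Moreover, $\Z_N^{-1}e^{-V_N}d\mu$ converges in total variation to $d\rho=\Z^{-1}e^{-V}d\mu$.
\item[(ii)] \textup{(non-normalizability)} If $U\notin\Hyp$, then $\Z=\infty$ for every $L\ge1$.
\end{itemize}
\end{theorem}

Next, we consider the partition function with a Wick-ordered $L^2$-cutoff,
\[
\Z^K=\int\ind_{\{|\M|\le K\}}e^{-V}d\mu .
\]

\begin{theorem}\label{THM:2}
Let $s=0$ and $L\ge1$, and let $P$ be any real polynomial on $\R^n$.
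\begin{itemize}
\item[(i)] \textup{(normalizability)} Suppose that $P+\eps|x|^4\in\Hyp$ for every $\eps>0$. Then there is $b>0$ such that
\begin{equation}\label{tamed}
\int e^{-V-A|\M|^b}d\mu<\infty
\end{equation}
for every $A>0$. In particular, $\Z^K<\infty$ for every $K>0$.
\item[(ii)] \textup{(non-normalizability)} Otherwise, $\Z^K=\infty$ for every $K>0$. In particular, \eqref{tamed} fails for all $A,b>0$.
\end{itemize}
\end{theorem}

\begin{remark}\label{REM:hom}
(i) Both criteria are first-order statements about the coefficients of $P$. By Tarski's theorem, normalizability is therefore decidable for polynomials with rational coefficients.

(ii) Let $P\ne0$ be homogeneous of degree $m\ge3$. Then $U\in\Hyp$ if and only if, after a rotation, $P$ is a positive definite form in some of the variables and is independent of the others. The sufficiency is clear. Conversely, $U\in\Hyp$ forces $P\ge0$, so $m$ is even. If $P(e)=0$ and $e\neq0$, then $U(te)=O(t^2)$, and hence $\partial^\ga P(e)=0$ for $|\ga|\le m-2$. The derivatives of odd order $m-1$ vanish as well, since $P\ge0$. Thus $P(e+\cdot)=P$, which proves the claim.

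(iii) The non-normalizability criterion \cite[Theorem 1.7 (ii)]{Nag}, in the arXiv version available to us, needs an additional hypothesis excluding cancellations between monomials. As stated, it applies to $P=(x_1-x_2)^4$, which is the scalar $\Phi^4$ interaction in rotated coordinates. We do not use any result of \cite{Nag}.
\end{remark}

\subsection{Fractional cases}

When $s>0$, the Wick constant grows like a power of $N$, and the value of the index matters.

\begin{theorem}\label{THM:3}
Let $0<s<\frac d{2m}$. If $U\notin\Hyp$, then $\Z=\infty$ for every $L\ge1$. If $U\in\Hyp$, the following statements hold.
\begin{itemize}
\item[(i)] \textup{(subcritical case)} If $s\ka_U<d$, then the conclusions of Theorem \ref{THM:1} \textup{(i)} hold.
\item[(ii)] \textup{(critical case)} Let $s\ka_U=d$, and let $\Z(\lambda)$ be the partition function with total potential $\lambda U$. For every $L\ge1$, there is $\lambda_*\in(0,\infty)$ such that $\Z(\lambda)<\infty$ for $0<\lambda<\lambda_*$ and $\Z(\lambda)=\infty$ for $\lambda>\lambda_*$.
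\item[(iii)] \textup{(supercritical case)} If $s\ka_U>d$, then $\Z=\infty$ for every $L\ge1$.
\end{itemize}
\end{theorem}

By \eqref{regime}, cases (ii) and (iii) require $\ka_U>2m$, so they never occur for a single field. For the potential in Example \ref{EX}, the interaction $V$ is defined for $s<d/32$, while the threshold is $s=d/40$.

For normalizability, the main step is Proposition \ref{PROP:mart}, a finite dimensional martingale inequality that we apply at each point of $\T$. It replaces the usual product estimates in Sobolev spaces, and it never separates a polynomial into monomials. It also loses no regularity, which lets us reach the critical case.

For non-normalizability, we suppress the low frequencies of the Gaussian field, so that the Wick counterterms are no longer compensated, and then add a deterministic profile. Detecting instability by Gaussian trial states and a change of Wick ordering goes back to Coleman \cite{Col}. Using the uncompensated counterterm to fit a blow-up profile under a mass cutoff is the method of Oh, Okamoto, and Tolomeo \cite{OOT}, Oh, Seong, and Tolomeo \cite{OST}, and Robert, Seong, Tolomeo, and Wang \cite{RSTW}. The new ingredients here are the link with hypoellipticity in Lemma \ref{LEM:wick}, and profiles that follow an algebraic curve in $\R^n$.

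\begin{remark}
We do not decide the case $\lambda=\lambda_*$ in Theorem \ref{THM:3} (ii), and we do not treat the mass cutoff for $s>0$.
\end{remark}

\section{Preliminary}

Throughout, $G$ is a standard Gaussian vector in $\R^n$.

\subsection{Variational formulation}

Our lower bounds come from Jensen's inequality in the following form. Let $\nu\ll\mu'$ be probability measures, let $\ell=\log\frac{d\nu}{d\mu'}$, and assume that $F,\ell\in L^1(\nu)$. If $\nu(\mathcal A)>0$, then
\begin{equation}\label{jensen}
\log\int_{\mathcal A}e^{-F}d\mu'\ge\log\nu(\mathcal A)-\frac1{\nu(\mathcal A)}\int_{\mathcal A}(F+\ell)\,d\nu .
\end{equation}

For upper bounds, we use a discrete-time form of the Bou\'e--Dupuis bound \cite{BD,BG}, in which time is the dyadic scale. Let $E_0$ be the space of $\R^n$-valued trigonometric polynomials with frequencies $|\xi|_\infty\le1$. For $k\ge1$, let $E_k$ be the corresponding space for $2^{k-1}<|\xi|_\infty\le2^k$. Let $u$ have law $\mu$, and let $g_k$ be its projection onto $E_k$. For $N=2^J$, we set
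\[
Y=u_N-u_1=g_1+\dots+g_J,\qquad \F_k=\sigma(g_1,\dots,g_k).
\]

\begin{lemma}\label{LEM:var}
Let $F$ be a continuous function of polynomial growth on $E_1\oplus\dots\oplus E_J$ such that $\E e^{-qF(Y)}<\infty$ for some $q>1$. Then there are $\F_k$-measurable random variables $v_k\in E_k$, with finite moments of all orders, such that $\Theta=v_1+\dots+v_J$ satisfies
\[
-\log\E e^{-F(Y)}\ge\E\Big[F(Y+\Theta)+\frac12\|\Theta\|_{H^\al}^2\Big].
\]
\end{lemma}

\begin{proof}
We follow Talagrand's tensorization argument \cite{Tal}. Choose $H^\al$-orthonormal bases of $E_1,\dots,E_J$, listed in this order. The coordinates $y_i$ of $Y$ are independent standard Gaussians. Let $\nu$ be the probability measure with density proportional to $e^{-F}$ with respect to the law of $Y$. By H\"older's inequality, $\nu$ has moments of all orders. Its relative entropy $\mathrm{Ent}(\nu)$ satisfies
\[
-\log\E e^{-F(Y)}=\int F\,d\nu+\mathrm{Ent}(\nu).
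\]

Define $y_i'$ recursively as the image of $y_i$ under the increasing map that sends $\mathcal N(0,1)$ to the conditional law, under $\nu$, of the $i$-th coordinate given that the preceding ones equal $y_1',\dots,y_{i-1}'$. Then $(y_i')$ has law $\nu$, and $y_i'$ is a function of $y_1,\dots,y_i$. The one-dimensional inequality of \cite{Tal} states that an increasing map $\tau$ sending $\mathcal N(0,1)$ to a measure $\nu_1$ satisfies $\frac12\E|\tau(y_i)-y_i|^2\le\mathrm{Ent}(\nu_1)$. With the chain rule for entropy, it gives $\frac12\sum_i\E|y_i'-y_i|^2\le\mathrm{Ent}(\nu)$. We take $\Theta$ to be the vector with coordinates $y_i'-y_i$.
\end{proof}

\subsection{Wiener chaos estimates}\label{SUB:wick}

Let $H_\ga(y;c)=e^{-\frac c2\Delta}y^\ga$ be the Hermite polynomials on $\R^n$. For any polynomial $Q$, $c\in\R$, and $b\ge0$, we have
\begin{equation}\label{heat}
\E\,Q_c(x+\sqrt b\,G)=Q_{c-b}(x),\qquad Q_c(x+y)=\sum_\ga\frac{\partial^\ga Q(x)}{\ga!}H_\ga(y;c).
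\end{equation}
The first identity shows that $V_N$ and $\M_N$ are martingales. The next lemma shows that they are bounded in $L^2(\mu)$.

\begin{lemma}\label{LEM:L2}
Let $W$ be a centered Gaussian trigonometric polynomial with $n$ independent components. Assume that the covariance of each component is the Fourier multiplier $\vartheta(\xi)$, where $0\le\vartheta(\xi)\le\jb\xi^{-2\al}$, and let $c$ be its pointwise variance. Then, for $1\le|\ga|\le m$ and $f\in L^2(\T)$,
\[
\E\Big|\int_\T f\,H_\ga(W;c)\,dz\Big|^2\les\|f\|_{L^2}^2,
\]
with a constant independent of $\vartheta$ and $f$.
\end{lemma}

\begin{proof}
Let $j=|\ga|$, and let $\Gamma$ be the covariance kernel. The left-hand side equals $\ga!\iint f(z)f(z')\Gamma(z-z')^j\,dz\,dz'$. By Young's inequality, the Fourier coefficients of $\Gamma^j$ are bounded by $C\|\jb\xi^{-2\al}\|_{\ell^{j/(j-1)}}^j$. This norm is finite because $2sj<d$.
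\end{proof}

We also use hypercontractivity \cite[Theorem I.22]{Sim}: an element $X$ of the Wiener chaoses of order at most $k$ satisfies $\|X\|_{L^r}\le(r-1)^{k/2}\|X\|_{L^2}$ for $r\ge2$.

\subsection{Estimates on polynomials}

The first lemma explains why hypoellipticity is the relevant condition.

\begin{lemma}\label{LEM:wick}
Let $U$ be a real polynomial of degree at most $m$.
\begin{itemize}
\item[(i)] If $c>0$ and $U_c\ge-B$ on $\R^n$, then $c^{|\ga|/2}|\partial^\ga U|\le C(U+B)$ for every $\ga\ne0$, where $C=C(n,m)$.
\item[(ii)] We have $U\in\Hyp$ if and only if $U_c(x)\to+\infty$ as $|x|\to\infty$ for every $c\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $x$, and let $q(y)=U_c(x+\sqrt c\,y)+B\ge0$. By \eqref{heat},
\[
\E|q(G)|=U(x)+B,\qquad \E\,\partial^\ga q(G)=c^{|\ga|/2}\partial^\ga U(x).
\]
On the finite dimensional space of polynomials of degree at most $m$, the map $q\mapsto\E|q(G)|$ is a norm and $q\mapsto\E\,\partial^\ga q(G)$ is linear. This proves (i).

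(ii) If $U\in\Hyp$, then $U_c=(1+o(1))U$ at infinity. Conversely, suppose that every $U_c$ tends to $+\infty$. Then (i) gives $\limsup_{|x|\to\infty}|\partial^\ga U|/U\le Cc^{-|\ga|/2}$, and we let $c\to\infty$.
\end{proof}

We next recall a consequence of the Tarski--Seidenberg theorem \cite[Appendix A.2]{Hor}. Let $f\not\equiv0$ and $H$ be continuous semi-algebraic functions on $\R^n$, with $H\to+\infty$ at infinity. Then there are $A>0$ and a rational number $a\ge0$ such that
\begin{equation}\label{TS}
\max\{|f(x)|:H(x)\le t\}=(A+o(1))\,t^a\qquad\text{as }t\to\infty .
\end{equation}
Taking $f=|x|$, we see that
\begin{equation}\label{TS1}
H(x)\ge|x|^\delta-C\qquad\text{for some }\delta\in(0,1).
\end{equation}
If $f=o(H)$ at infinity, then $a<1$ in \eqref{TS}, and so
\begin{equation}\label{TS2}
|f|\les(1+|H|)^{1-\delta}\qquad\text{for some }\delta\in(0,1).
\end{equation}

Given $\ka>m$ and a polynomial $Q$ of degree at most $m$, we define
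\[
R_Q(x)=\max\Big(1,\ \max_{1\le|\ga|\le m}|\partial^\ga Q(x)|^{\frac1{\ka-|\ga|}}\Big).
\]
Thus $|\partial^\ga Q|\le R_Q^{\ka-|\ga|}$ for all $\ga\neq0$. For $U\in\Hyp$ of degree at most $m$, we set
\[
\Lambda_\ka(U)=\limsup_{|x|\to\infty}\frac{R_U(x)^\ka}{U(x)} .
\]

\begin{lemma}\label{LEM:index}
Let $U\in\Hyp$ have degree at most $m$. The index $\ka_U$ exists, is rational, and is at least $\deg U$. For $\ka>m$, the number $\Lambda_\ka(U)$ is zero if $\ka_U<\ka$, positive and finite if $\ka_U=\ka$, and infinite if $\ka_U>\ka$.
\end{lemma}

\begin{proof}
For each $\ga\ne0$ with $\partial^\ga U\not\equiv0$, let $a_\ga\in[0,1)$ be the exponent in \eqref{TS} for $f=\partial^\ga U$ and $H=U$. Then \eqref{index} holds exactly when $a_\ga\le1-|\ga|/\ka$ for all these $\ga$. Hence $\ka_U=\max_\ga|\ga|/(1-a_\ga)$.

Now let $\ka>m$. By \eqref{TS}, the upper limit of $|\partial^\ga U|/U^{1-|\ga|/\ka}$ at infinity is zero, positive and finite, or infinite, according as $a_\ga$ is smaller than, equal to, or larger than $1-|\ga|/\ka$. In the last two cases, we use that the maximizers in \eqref{TS} tend to infinity, since $a_\ga>0$.
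\end{proof}

Finally, the function $R_Q$ varies slowly. For $1\le j=|\ga|\le m$, Taylor's formula gives
\[
|\partial^\ga Q(x')|\les R_Q(x)^{\ka-j}\Big(1+\frac{|x-x'|}{R_Q(x)}\Big)^{m-j}.
\]
Since $\frac{m-j}{\ka-j}\le\frac m\ka$, it follows that
\begin{equation}\label{slow}
R_Q(x')^\ka\les R_Q(x)^{\ka-m}\big(R_Q(x)+|x-x'|\big)^m ,
\end{equation}
with a constant that depends only on $n$, $m$, and $\ka$.

\section{Normalizability}

In this section, we prove the upper bounds on the partition functions.

\subsection{A martingale estimate}

If $X$ is independent of a Gaussian vector $Y$ with covariance $c\,\mathrm{Id}$, then $\E Q_c(X+Y)=\E Q(X)$ by \eqref{heat}. The following proposition bounds the error in this identity when $X$ is the endpoint of an adapted process.

\begin{proposition}\label{PROP:mart}
Let $\ka>2m$, $\sigma>1$, and $C_0>0$. Let $(\F_k)_{k=0}^J$ be a filtration, and let $X_0,\dots,X_J$ be adapted $\R^n$-valued random variables with finite moments of all orders. For $1\le k\le J$, let $g_k$ be $\F_k$-measurable and independent of $\F_{k-1}$, with law $\mathcal N(0,a_k\mathrm{Id})$ on $\R^n$, where $a_k\le C_0\sigma^{2k}$. Set
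\[
X=X_J,\qquad Y=\sum_{k=1}^Jg_k,\qquad c=\sum_{k=1}^Ja_k,\qquad \mathcal C=\sum_{k=1}^J\sigma^{(\ka-2)k}|X_k-X_{k-1}|^2 .
\]
Then, for every polynomial $Q$ of degree at most $m$ and every $\eps>0$,
\[
\big|\E Q_c(X+Y)-\E Q(X)\big|\le\eps\,\E\mathcal C+C_\eps\,\E R_Q(X)^\ka .
\]
The constant $C_\eps$ depends only on $n,m,\ka,\sigma,C_0$, and $\eps$.
\end{proposition}

\begin{proof}
Write $R=R_Q$. By \eqref{heat}, it suffices to prove the same bound for $|\E[H_\ga(Y;c)F(X)]|$, where $F=\partial^\ga Q$ and $1\le j:=|\ga|\le m$. We measure all quantities at the scale $\sigma^k$ by setting
\[
t_k=\frac{R(X)}{\sigma^k},\qquad t_k'=\frac{R(X_{k-1})}{\sigma^k},\qquad e_k=\frac{|X-X_{k-1}|}{\sigma^k},\qquad \eta_k=\frac{|g_k|}{\sigma^k}.
\]
Let $p=2(\ka-m)$, so that $p>\ka>2$, and let $\psi(t)=\min(t,1)^p$.

\smallskip\noindent
\emph{Step 1: summation over scales.} We have
\[
\sigma^{\frac{\ka k}2}e_k\le\sum_{l\ge k}\sigma^{-\frac{(\ka-2)(l-k)}2}\,\sigma^{\frac{(\ka-2)l}2}|X_l-X_{l-1}| .
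\]
Young's convolution inequality therefore gives the first bound in
\begin{equation}\label{sums}
\sum_k\sigma^{\ka k}e_k^2\les\mathcal C,\qquad
\sum_k\sigma^{\ka k}\Big(\psi(t_k)+t_k^{\ka-\frac12}\ind_{\{t_k\ge1\}}\Big)\les R(X)^\ka .
\end{equation}
For the second bound, write $\sigma^{\ka k}=R(X)^\ka t_k^{-\ka}$ and sum geometric series, using $p>\ka$.

\smallskip\noindent
\emph{Step 2: exchanging $t_k$ and $t_k'$.} We claim that, for $B\ge1$ and $\eps\in(0,1]$,
\begin{equation}\label{exchange}
B\psi(t_k')\le\eps e_k^2+C_\eps B^{1+\frac p2}\psi(t_k),\qquad
B\psi(t_k)\le\eps e_k^2+C_\eps B^{1+\frac p2}\psi(t_k').
\end{equation}
By symmetry, we only prove the first inequality. Drop the index $k$, and put $\theta=\sqrt{\eps/B}\le1$. If $t'\le t$, there is nothing to prove. If $t'\le\theta e$, then $B\psi(t')\le Bt'^2\le\eps e^2$. In the remaining case, $t+e\le2t'/\theta$, and \eqref{slow} gives
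\[
t'^{\ka}\les t^{\ka-m}(t+e)^m\les t^{\ka-m}(t'/\theta)^m .
\]
Since $m\le\ka-m$, this implies $t'\les t/\theta$. Hence $\psi(t')\les\theta^{-p}\psi(t)$, as required.

\smallskip\noindent
\emph{Step 3: martingale differences.} By \eqref{heat}, $W_k=H_\ga(g_1+\dots+g_k;a_1+\dots+a_k)$ is a martingale with $W_0=0$. Since $X_{k-1}$ and $t_k'$ are $\F_{k-1}$-measurable,
\[
\E[W_JF(X)]=\sum_{k=1}^J\E\Big[(W_k-W_{k-1})\big(F(X)-F(X_{k-1})\ind_{\{t_k'\le1\}}\big)\Big].
\]
Let $S_k=1+\sum_{l\le k}\sigma^{l-k}\eta_l$. Then $|W_k-W_{k-1}|\les\sigma^{jk}S_k^m$, and so
\begin{equation}\label{md}
|\E[W_JF(X)]|\les\E\sum_k\sigma^{\ka k}S_k^mD_k,\qquad
D_k=\frac{|F(X)-F(X_{k-1})\ind_{\{t_k'\le1\}}|}{\sigma^{(\ka-j)k}} .
\end{equation}
We estimate $S_k^mD_k$ pointwise, using $|\partial^\beta F|\le R^{\ka-j-|\beta|}$. Drop the index $k$ again, and set $\Psi=\psi(t)+\psi(t')$.

Suppose first that $\max(t,t')>1$. Then $\Psi\ge1$ and $D\le2\max(t,1)^{\ka-1}$. If $t\ge S^{2m}$, this gives $S^mD\le2t^{\ka-1/2}$. Otherwise it gives $S^mD\le2S^{2m\ka}\Psi$.

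Suppose next that $t,t'\le1$. If $e\ge1$, then $D\le t^{\ka-j}+t'^{\ka-j}\les e\sqrt\Psi$. If $e\le1$, Taylor's formula gives
\[
D\les\sum_{i=1}^{m-j}t^{\ka-j-i}e^i\les t^{\ka-m}e\le e\sqrt\Psi .
\]
In both cases, $S^mD\le\eps e^2+C_\eps S^{2m}\Psi$.

We combine these bounds and remove $\psi(t')$ by \eqref{exchange}. With $r=2m\ka(1+\frac p2)$, we obtain
\begin{equation}\label{pointwise}
S_k^mD_k\le2\eps e_k^2+2t_k^{\ka-\frac12}\ind_{\{t_k\ge1\}}+C_\eps S_k^r\psi(t_k).
\end{equation}

\smallskip\noindent
\emph{Step 4: removing the random weights.} In view of \eqref{sums}, \eqref{md}, and \eqref{pointwise}, it remains to prove that, for every $\eps'>0$,
\begin{equation}\label{weights}
\E\sum_k\sigma^{\ka k}S_k^r\psi(t_k)\les\eps'\,\E\mathcal C+C_{\eps'}\E R(X)^\ka .
\end{equation}
The terms of $S_k$ with $\eta_l<k-l$ have a bounded sum. Consequently,
\[
S_k^r\les\sum_{l\le k}(1+\eta_l)^r\,\ind_{\{k\le l+\eta_l\}} .
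\]
We also have $\psi(t_k)\le\psi(t_l)$ for $k\ge l$. Summing first over $k$, we get
\[
\sum_k\sigma^{\ka k}S_k^r\psi(t_k)\les\sum_l\sigma^{\ka l}B_l\,\psi(t_l),\qquad B_l=(1+\eta_l)^r\sigma^{\ka\eta_l}.
\]
Each moment of $B_l$ is bounded uniformly in $l$, because $\eta_l$ has Gaussian tails. Moreover, $B_l$ is independent of $t_l'$. We apply the second inequality in \eqref{exchange}, use this independence, and then apply the first inequality with a constant $B$:
\begin{align*}
\E[B_l\psi(t_l)]&\le\eps'\,\E e_l^2+C_{\eps'}\E\big[B_l^{1+\frac p2}\big]\,\E\psi(t_l')\\
&\le2\eps'\,\E e_l^2+C'_{\eps'}\E\psi(t_l).
\end{align*}
Now \eqref{weights} follows from \eqref{sums}.
\end{proof}

We return to the torus and to the notation of Lemma \ref{LEM:var}.

\begin{corollary}\label{COR:mart}
Let $\ka>2m$ satisfy $s\ka\le d$. Let $\phi\in E_0$ be deterministic, let $\Theta$ be as in Lemma \ref{LEM:var}, and set $X=\phi+\Theta$. For every polynomial $Q$ of degree at most $m$ and every $\eps>0$,
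\[
\E\int_\T Q_{c_N}(X+Y)\,dz\ge\E\int_\T\big(Q-C_\eps R_Q^\ka\big)(X)\,dz-\eps\,\E\|\Theta\|_{H^\al}^2 .
\]
The constant $C_\eps$ depends only on $d,\al,n,m,\ka$, and $\eps$.
\end{corollary}

\begin{proof}
Let $\sigma=2^{d/\ka}\ge2^s$. Uniformly in $L\ge1$, we have $c_1\les1$, and each component of $g_k(z)$ has variance $a_k\les2^{2sk}\le\sigma^{2k}$. These variances add up to $c_N-c_1$. For each $z$, we apply Proposition \ref{PROP:mart} to the polynomial $Q_{c_1}$ and to $X_k=(\phi+v_1+\dots+v_k)(z)$, and we integrate in $z$. Since $\sigma^{\ka-2}\le2^{d-2s}=2^{2\al}$, we have $\int_\T\mathcal C\,dz\les\|\Theta\|_{H^\al}^2$. Finally, $R_Q\ge1$ and $c_1\les1$ imply that $R_{Q_{c_1}}\les R_Q$ and $|Q_{c_1}-Q|\les R_Q^\ka$.
\end{proof}

\subsection{Bound on the partition function}

\begin{proposition}\label{PROP:up}
Let $\ka>2m$ satisfy $s\ka\le d$. There is $\Lambda_->0$, depending only on $d,\al,n,m$, and $\ka$, with the following property. If $U\in\Hyp$ and $\Lambda_\ka(U)<\Lambda_-$, then $\log\Z\le CL^d$ for all $L\ge1$.
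\end{proposition}

\begin{proof}
Let $\eps=(1-2^{-\al})/8$, and let $\Lambda_-=1/(2C_\eps)$, with $C_\eps$ as in Corollary \ref{COR:mart}. By the hypothesis and \eqref{TS1}, there is $\delta\in(0,1)$ such that
\begin{equation}\label{coercive}
U-C_\eps R_U^\ka\ge\tfrac12U-C\ge|x|^\delta-C' .
\end{equation}

We first integrate over the frequencies $|\xi|_\infty>1$. Fix $N=2^J$ and $\phi\in E_0$, and let
\[
F(Y)=V_N(\phi+Y)=\int_\T U_{c_N}(\phi+Y)\,dz-\tfrac12\|\phi\|_{L^2}^2-\tfrac12\|Y\|_{L^2}^2+\tfrac12nc_NL^d .
\]
The polynomial $U_{c_N}$ is bounded below by Lemma \ref{LEM:wick} (ii). On $E_1\oplus\dots\oplus E_J$, we have $\|\cdot\|_{L^2}^2\le2^{-\al}\|\cdot\|_{H^\al}^2$. Hence Lemma \ref{LEM:var} applies with $1<q<2^\al$. Since $\E\|Y\|_{L^2}^2\le nc_NL^d$, it gives, with $X=\phi+\Theta$,
\[
-\log\E e^{-F(Y)}\ge\E\Big[\int_\T U_{c_N}(X+Y)\,dz-\jb{\Theta,Y}_{L^2}+4\eps\|\Theta\|_{H^\al}^2\Big]-\tfrac12\|\phi\|_{L^2}^2 .
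\]
By \eqref{regime}, we have $4\al>d$, and so $\E\|Y\|_{H^{-\al}}^2\les L^d$. It follows that
\[
\E|\jb{\Theta,Y}_{L^2}|\le\eps\,\E\|\Theta\|_{H^\al}^2+CL^d .
\]
We now use Corollary \ref{COR:mart}, the bound \eqref{coercive}, and the pointwise inequality $|\phi|^\delta\le|X|^\delta+\eps|\Theta|^2+C$. This yields
\begin{equation}\label{conditional}
\E e^{-V_N(\phi+Y)}\le\exp\Big(\tfrac12\|\phi\|_{L^2}^2-\int_\T|\phi|^\delta dz+CL^d\Big).
\end{equation}

It remains to integrate over $\phi=u_1$. The space $E_0$ has dimension $nD^d$, where $D=2\lfloor L/2\pi\rfloor+1\sim L$. Let $d\phi$ be the Lebesgue measure on $E_0$ given by the $L^2$ inner product. The law of $u_1$ has density at most $\exp(CL^d-\frac12\|\phi\|_{L^2}^2)$. Thus \eqref{conditional} gives
\[
\Z_N\le e^{CL^d}\int_{E_0}\exp\Big(-\int_\T|\phi|^\delta dz\Big)d\phi .
\]
Let $\mathcal G\subset\T$ be the grid of mesh $L/D$, and put $\omega=(L/D)^d\sim1$. By the discrete Parseval identity, for each $z$ the map $\phi\mapsto(\sqrt\omega\,\phi(z+y))_{y\in\mathcal G}$ is an isometry from $E_0$ onto $(\R^n)^{\mathcal G}$. Moreover, $\int_\T|\phi|^\delta dz$ is the average over $z\in\T$ of $\omega\sum_{y\in\mathcal G}|\phi(z+y)|^\delta$. By Jensen's inequality, the last integral over $E_0$ is therefore at most
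\[
\Big(\int_{\R^n}e^{-\omega^{1-\delta/2}|x|^\delta}dx\Big)^{D^d}\le e^{CL^d}.
\]
All constants are independent of $N$ and $L$, so the result follows from \eqref{ZN}.
\end{proof}

\subsection{Proof of Theorem \ref{THM:2} (i)}

Here $s=0$, and $L$ is fixed. Let $H=1+|P|+|x|^4$. Since $P+|x|^4\in\Hyp$, we have $\partial^\ga P=o(H)$ for all $\ga\ne0$. By \eqref{TS2}, we can choose $\ka>2m$ so large that $R_P^\ka\les H^{1-\delta}$ for some $\delta>0$. Since $P+\eps|x|^4$ is bounded below for every $\eps>0$, the negative part of $P$ is $o(|x|^4)$. By \eqref{TS2} again, it is $O(\jb x^{4-\delta'})$ for some $\delta'>0$. Hence there is $a\in(2,4)$ such that
\begin{equation}\label{suba}
P-C_{1/4}R_P^\ka\ge P-|P|-C\jb x^{a}\ge-C'\jb x^a ,
\end{equation}
where $C_{1/4}$ is the constant of Corollary \ref{COR:mart}.

Fix $b>\max(m,\frac2{4-a})$, $A>0$, $N=2^J$, and $\phi\in E_0$. The function
\[
F(Y)=V_N(\phi+Y)+A|\M_N(\phi+Y)|^b
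\]
is bounded below on $E_1\oplus\dots\oplus E_J$. By Lemma \ref{LEM:var}, Corollary \ref{COR:mart}, and \eqref{suba},
\begin{equation}\label{cut1}
-\log\E e^{-F(Y)}\ge\E\Big[\tfrac14\|\Theta\|_{H^\al}^2-C'\|X\|_{L^a}^a+A|\M_N(X+Y)|^b\Big]-C,
\end{equation}
after enlarging $C'$, where $X=\phi+\Theta$.

We control $\|X\|_{L^2}$ by the Wick mass as in \cite[Section 3]{RSTW}. Let $\theta=(4-a)/4$. We have
\[
\|X\|_{L^2}^2=\M_N(X+Y)-\M_N(Y)-2\jb{X,Y}_{L^2},\qquad
|\jb{X,Y}_{L^2}|\le\|Y\|_{H^{-\al\theta}}\|X\|_{L^2}^{1-\theta}\|X\|_{H^\al}^\theta .
\]
By Young's inequality,
\[
\|X\|_{L^2}^2\les1+|\M_N(X+Y)|+|\M_N(Y)|+\|Y\|_{H^{-\al\theta}}^2\|X\|_{H^\al}^{2\theta}.
\]
Since $\al=d/2$, the Gagliardo--Nirenberg inequality reads $\|X\|_{L^a}^a\les\|X\|_{L^2}^2\|X\|_{H^\al}^{a-2}$. As $a-2+2\theta<2$ and $b>\frac2{4-a}$, another application of Young's inequality gives
\[
C'\|X\|_{L^a}^a\le\tfrac18\|X\|_{H^\al}^2+A|\M_N(X+Y)|^b+C\big(1+|\M_N(Y)|+\|Y\|_{H^{-\al\theta}}\big)^C .
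\]
The last term has expectation bounded uniformly in $N$, by Lemma \ref{LEM:L2} and hypercontractivity. We insert this into \eqref{cut1} and use $\|X\|_{H^\al}^2=\|\phi\|_{H^\al}^2+\|\Theta\|_{H^\al}^2$. The result is
\[
\E e^{-F(Y)}\le C\exp\big(\tfrac18\|\phi\|_{H^\al}^2\big).
\]
The right-hand side is independent of $N$ and integrable against the law of $u_1$. Fatou's lemma now proves \eqref{tamed}. \qed

\section{Non-normalizability}

In this section, $L$ is fixed, and constants may depend on it. Constant profiles suffice for Theorems \ref{THM:1} and \ref{THM:3}. The mass cutoff in Theorem \ref{THM:2} requires concentrated ones.

\subsection{Constant profiles}

\begin{proposition}\label{PROP:low}
If $\Z<\infty$, then $U\in\Hyp$. If in addition $s>0$, then $\Lambda_{d/s}(U)\le\Lambda_+$, where $\Lambda_+<\infty$ depends only on $d,\al,n,m$, and $L$.
\end{proposition}

\begin{proof}
In this proof, the constants $C$ do not depend on $U$. Write $u_N=x+u'$, where $x\sim\mathcal N(0,L^{-d}\mathrm{Id})$ is the mean of $u$. For fixed $x$, we apply \eqref{jensen} to the integral over $u'$, taking for $\nu$ the law of $u'/\sqrt2$ and for $\mathcal A$ the whole space. The relative entropy $\int\ell\,d\nu$ is proportional to the number of modes, and so it is at most $CN^d$. By \eqref{heat},
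\[
\E\,P_{c_N}\big(x+u'(z)/\sqrt2\big)=P_b(x),\qquad b=\tfrac12(c_N+L^{-d}).
\]
We have $P_b+\frac12|x|^2=U_b+\frac12nb$ and $b\les N^d$. Integrating in $x$ and using \eqref{ZN}, we get
\begin{equation}\label{zero}
\int_{\R^n}e^{-L^dU_b(x)}dx\le\Z e^{CN^d}.
\end{equation}

Let $N$ be so large that $b-1\ge c_N/4$. By \eqref{heat} and Jensen's inequality,
\[
e^{-L^dU_{b-1}(x)}\le\E\,e^{-L^dU_b(x+G)} .
\]
By \eqref{zero}, the right-hand side is at most $\Z e^{CN^d}$. It also tends to zero as $|x|\to\infty$, by dominated convergence. Therefore
\[
U_{b-1}\ge-|\log\Z|-CN^d\qquad\text{and}\qquad U_{b-1}(x)\to+\infty .
\]
Fatou's lemma shows that $U(x)=\E\,U_{b-1}(x+\sqrt{b-1}\,G)\to+\infty$. Lemma \ref{LEM:wick} (i) gives
\begin{equation}\label{deriv}
c_N^{|\ga|/2}|\partial^\ga U(x)|\le C\big(|U(x)|+|\log\Z|+N^d\big)
\end{equation}
for all $x$, all $\ga\ne0$, and all large $N$. Letting first $|x|\to\infty$ and then $N\to\infty$, we conclude that $U\in\Hyp$.

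If $s>0$, then $c_N\sim N^{2s}$, and we choose $N=\lceil U(x)^{1/d}\rceil$ in \eqref{deriv}. For all sufficiently large $|x|$, this gives $|\partial^\ga U(x)|\le CU(x)^{1-s|\ga|/d}$, which is the required bound on $\Lambda_{d/s}(U)$.
\end{proof}

\subsection{Blow-up profiles}

In this subsection and the next, $s=0$, and we assume that $P+\eps|x|^4\notin\Hyp$ for some $\eps>0$. The set where the Wick-ordered potential is negative may be a thin curved valley. We first find a curve along it.

\begin{lemma}\label{LEM:curve}
There are $c\ge0$, $\eps_0>0$, an integer $q\ge1$, and a smooth map $\zeta:[0,\infty)\to\R^n$ vanishing near $0$, such that $|\zeta(t)|\sim t^q$ for large $t$, and
\begin{equation}\label{curve}
|\zeta^{(i)}(t)|\les_it^{q-i},\qquad P_c(\zeta(t))\le C-\eps_0t^{4q}\qquad\text{for all }t>0,\ i\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the semi-algebraic sets $\Sigma_{c,\eps}=\{x\ne0:P_c(x)\le-\eps|x|^4\}$ for $c\ge0$ and $\eps>0$. If all of them were bounded, then
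\[
(P+\eps|x|^4)_c=P_c+\eps|x|^4+O(\jb x^2)
\]
would tend to $+\infty$ for all $c\ge0$ and $\eps>0$. By Lemma \ref{LEM:wick} (ii), this contradicts our assumption.

Hence some $\Sigma_{c,\eps}$ is unbounded, and $0$ lies in the closure of its image $\Sigma'$ under $x\mapsto x/|x|^2$. The curve selection lemma \cite[Proposition 8.1.13]{BCR} provides a real analytic map $\varphi:(-1,1)\to\R^n$ with $\varphi(0)=0$ and $\varphi((0,1))\subset\Sigma'$. Let $q$ be its order of vanishing at $0$. For large $t$,
\[
\frac{\varphi(1/t)}{|\varphi(1/t)|^2}=t^q\varphi_1(1/t)\in\Sigma_{c,\eps},
\]
where $\varphi_1$ is analytic near $0$ and $\varphi_1(0)\ne0$. We obtain $\zeta$ by multiplying this curve by a smooth cutoff that is supported on large $t$ and equals $1$ near infinity.
\end{proof}

For a large integer $M$, let
\[
b=(1-M^{-d})\,c_M\sim\log M .
\]
This is the variance that we will remove from the field. The profile below uses the mass $nbL^d$ that is released.

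\begin{lemma}\label{LEM:profile}
There is $\eps_1>0$ such that, for all large $M$, there is $h\in C^\infty(\T;\R^n)$ with
\begin{gather}
\|h\|_{L^\infty}^2+\|h\|_{H^{d/2}}^2\les M^d\log M,\label{h1}\\
\|h\|_{L^2}^2=nbL^d+O(M^{-d/2}\log M),\label{h2}\\
\int_\T P_b(h)\,dz\le-\eps_1M^d(\log M)^2.\label{h3}
\end{gather}
\end{lemma}

\begin{proof}
Let $B\subset\R^d$ be the ball of radius $\frac14$ about the origin. Fix $\chi\in C_c^\infty(2B)$ with $\chi=1$ on $B$. Let $f=f_0^d$, where $f_0\in C_c^\infty(B;[0,1])$ is not identically zero. Then $|\partial^\beta f|\les f^{1-|\beta|/d}$ for $|\beta|\le d$. By the intermediate value theorem, we can choose $T$ such that
\[
\int_{B}|\zeta(Tf(y))|^2dy=nbL^dM^d .
\]
Lemma \ref{LEM:curve} then gives $T^{2q}\sim M^d\log M$.

The curve $\zeta$ is adapted to the Wick constant $c$, whereas \eqref{h3} involves $b>c$. We correct for this by a small shift. Define
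\[
I(w)=\int_BP_b\big(\zeta(Tf(y))+w\big)\,dy,\qquad w\in\R^n .
\]
This is a polynomial of degree at most $m$. By \eqref{heat} and \eqref{curve},
\[
\E\,I(\sqrt{b-c}\,G)=\int_BP_c(\zeta(Tf))\,dy\le C-\eps_0T^{4q}\int_B f^{4q}dy .
\]
Gauss--Hermite quadrature provides a finitely supported probability measure on $\R^n$ whose moments up to order $m$ are those of $G$. Hence there is $w$ with $|w|\les\sqrt b$ and $I(w)\le\E\,I(\sqrt{b-c}\,G)$. We set
\[
h(z)=\zeta\big(Tf(Mz)\big)+w\,\chi(Mz),
\]
regarded as a function on $\T$.

The contribution of $M^{-1}B$ to the integral in \eqref{h3} is $M^{-d}I(w)$. Outside this ball, $|h|\les\sqrt b$, and so $|P_b(h)|\les b^{m/2}$. Since $M^{-d}T^{4q}\sim M^d(\log M)^2$, this proves \eqref{h3}. The terms of $\|h\|_{L^2}^2$ that involve $w$ are $O(M^{-d}T^q\sqrt b)$, which proves \eqref{h2}.

For $1\le|\beta|\le d$, the derivative $\partial^\beta[\zeta(Tf)]$ is a sum of terms $T^i\zeta^{(i)}(Tf)\,\partial^{\beta_1}f\cdots\partial^{\beta_i}f$ with $\beta_1+\dots+\beta_i=\beta$. Each term vanishes where $f=0$. Elsewhere it is bounded by a constant times
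\[
T^i(Tf)^{q-i}f^{i-|\beta|/d}=T^qf^{q-|\beta|/d}\le T^q .
\]
It follows that $\|h\|_{L^\infty}\les T^q$, $\|h\|_{L^2}\les M^{-d/2}T^q$, and $\|h\|_{H^d}\les M^{d/2}T^q$. Interpolation gives \eqref{h1}.
\end{proof}

\subsection{Proof of Theorem \ref{THM:2} (ii)}

Let $u$ have law $\mu$, and let $\nu$ be the law of $h+W$, where
\[
W=M^{-d/2}u_M+(u-u_M).
\]
The fluctuations of $V$ under $\nu$ can be much larger than its mean, because $P$ may grow quickly away from the valley. We therefore show that the cutoff event $\mathcal A=\{|\M|\le K\}$ fails with probability smaller than any power of $M$.

We start with the density. In the $H^\al$-orthonormal real Fourier basis, the coordinates of $h+W$ are $h_i+\theta_iy_i$. Here the $y_i$ are independent standard Gaussians, $\theta_i=M^{-d/2}$ for the $O(M^d)$ low modes, and $\theta_i=1$ otherwise. Thus $\nu\ll\mu$, and $\ell=\log\frac{d\nu}{d\mu}$ satisfies
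\[
\ell(h+W)=\tfrac12\|h\|_{H^\al}^2+\sum_i\theta_ih_iy_i+\sum_i\Big(\frac{\theta_i^2-1}2\,y_i^2-\log\theta_i\Big).
\]
By \eqref{h1},
\begin{equation}\label{ell}
\|\ell\|_{L^2(\nu)}\les M^d\log M .
\end{equation}

Next, we consider the interaction. For $N\ge M$, each component of $W_N(z)$ has variance $c_N-b$. By \eqref{heat},
\[
V_N(h+W)=\sum_\ga\frac1{\ga!}\int_\T\partial^\ga P_b(h_N)\,H_\ga(W_N;c_N-b)\,dz ,
\]
where $h_N$ is the frequency projection of $h$. The terms with $\ga\ne0$ have mean zero. As $N\to\infty$, we have $h_N\to h$ uniformly and $V_N\to V$ $\nu$-almost surely. By Lemma \ref{LEM:L2}, the sequence $V_N$ is bounded in $L^2(\nu)$. Passing to the limit and using \eqref{h1} and \eqref{h3}, we obtain
\begin{equation}\label{Vnu}
\int V\,d\nu=\int_\T P_b(h)\,dz\le-\eps_1M^d(\log M)^2,\qquad \|V\|_{L^2(\nu)}\les M^C .
\end{equation}

Finally, we consider the mass. We have
\[
\M_N(h+W)=\big(\|h_N\|_{L^2}^2-nbL^d\big)+2\jb{h,W_N}_{L^2}+\int_\T\big(|W_N|^2-n(c_N-b)\big)dz .
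\]
The covariance multiplier $\vartheta$ of $W$ equals $M^{-d}\jb\xi^{-d}$ for $|\xi|_\infty\le M$ and $\jb\xi^{-d}$ otherwise. In particular, $\sup\vartheta\le M^{-d}$ and $\sum_\xi\vartheta(\xi)^2\les M^{-d}$. The last two terms above are centered, and their variances are therefore $O(M^{-d}\log M)$ and $O(M^{-d})$. Together with \eqref{h2}, this gives $\|\M\|_{L^2(\nu)}\les M^{-d/2}\log M$. By hypercontractivity and Markov's inequality,
\begin{equation}\label{Ac}
\nu(\mathcal A^c)\les_{K,r}M^{-r}\qquad\text{for every }r>0 .
\end{equation}

By \eqref{ell}, \eqref{Vnu}, \eqref{Ac}, and the Cauchy--Schwarz inequality, $\int_{\mathcal A^c}|V+\ell|\,d\nu\to0$ as $M\to\infty$. Hence, for large $M$,
\[
\int_{\mathcal A}(V+\ell)\,d\nu\le-\eps_1M^d(\log M)^2+CM^d\log M .
\]
Since $\nu(\mathcal A)\to1$, the inequality \eqref{jensen} gives $\log\Z^K\ge\frac12\eps_1M^d(\log M)^2$ for all large $M$. Therefore $\Z^K=\infty$. \qed

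\subsection{Proof of Theorems \ref{THM:1} and \ref{THM:3}}

If $U\notin\Hyp$, then $\Z=\infty$ by Proposition \ref{PROP:low}. We assume from now on that $U\in\Hyp$.

Suppose that $s\ka_U<d$, which always holds when $s=0$. By \eqref{regime}, we can choose $\ka>\max(\ka_U,2m)$ with $s\ka\le d$. Then $\Lambda_\ka(U)=0$ by Lemma \ref{LEM:index}, and Proposition \ref{PROP:up} gives $\log\Z\le CL^d$. Since $e^{-V_N}\to e^{-V}$ almost surely and $\Z_N\to\Z$, Scheff\'e's lemma gives convergence in $L^1(\mu)$. The measures therefore converge in total variation. This proves Theorem \ref{THM:1} and Theorem \ref{THM:3} (i).

Now let $s>0$ and $\ka=d/s>2m$. If $\ka_U>\ka$, then $\Lambda_\ka(U)=\infty$, and Proposition \ref{PROP:low} gives $\Z=\infty$. This proves Theorem \ref{THM:3} (iii).

If $\ka_U=\ka$, then $0<\Lambda_\ka(U)<\infty$. Replacing $U$ by $\lambda U$ multiplies the ratio $|\partial^\ga U|^{\ka/(\ka-|\ga|)}/U$ by $\lambda^{|\ga|/(\ka-|\ga|)}$. Hence $\Lambda_\ka(\lambda U)$ tends to $0$ as $\lambda\to0$, and to $\infty$ as $\lambda\to\infty$. The constants $\Lambda_-$ and $\Lambda_+$ do not depend on the polynomial. By Propositions \ref{PROP:up} and \ref{PROP:low}, $\Z(\lambda)$ is thus finite for small $\lambda>0$ and infinite for large $\lambda$. The interaction is affine in $\lambda$, so H\"older's inequality shows that $\{\lambda>0:\Z(\lambda)<\infty\}$ is an interval. Taking $\lambda_*$ to be its right endpoint proves Theorem \ref{THM:3} (ii). \qed

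\end{document}
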